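\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Mov}{Mov}
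\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}

\begin{document}
\title[Canonical derived equivalences]{Canonical derived equivalences for hyper-K\"ahler varieties and their quotients via windows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the $D$-equivalence conjecture, over every field of characteristic zero, for all varieties with numerically trivial canonical class whose Beauville--Bogomolov decomposition has no strict Calabi--Yau factor of dimension $\geq 4$. This includes Enriques manifolds and hyper-K\"ahler varieties of any deformation type. The proof attaches to each symplectic flop and each general real $B$-field a canonical kernel, characterized by slope inequalities. For hyper-K\"ahler varieties, the composition of these kernels along a chain of flops depends only on the birational map.
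\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

The ground field $k$ is any field of characteristic zero, and all functors are $k$-linear. A variety over $k$ is called hyper-K\"ahler if it is so over $\bar k$. We study the following conjecture of Bondal--Orlov \cite{BO} and Kawamata \cite{Kaw}.

\begin{conj}[$D$-equivalence conjecture]\label{conj}
Let $X,X'$ be smooth projective geometrically connected varieties with numerically trivial canonical class. If they are birational, then $D^b(X)\simeq D^b(X')$.
\end{conj}

By the Beauville--Bogomolov theorem, a finite \'etale cover of $X_{\bar k}$ is a product of an abelian variety, hyper-K\"ahler varieties, and strict Calabi--Yau varieties of dimension $\geq 3$. Our main result restricts only the factors of the last kind.

\begin{thm}\label{main}
Conjecture \ref{conj} holds over $k$ whenever $X_{\bar k}$ has no strict Calabi--Yau factor of dimension $\geq 4$. In particular, it holds over $k$ for all hyper-K\"ahler varieties and all Enriques manifolds.
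\end{thm}

Over $\BC$, the case of threefolds is due to Bridgeland \cite{Bri}, that of Mukai flops to Kawamata \cite{Kaw} and Namikawa \cite{Nam2}, and that of moduli spaces on $K3$ surfaces to Halpern-Leistner \cite{DHL}. Maulik--Shen--Yin--Zhang \cite{MSYZ} treated all complex varieties of $K3^{[n]}$-type. The other known deformation types were then treated by Hartlieb--Shah \cite{HS}, Ling \cite{Ling}, and Donovan--Wang--Zhang \cite{DWZ}. Kaledin \cite{Kal2} had earlier obtained equivalences between arbitrary symplectic resolutions, \'etale locally on the base.

The equivalences of \cite{MSYZ} depend on auxiliary varieties and twistor paths, and those of \cite{Kal2} on a reduction modulo a prime. To pass to a non-closed field or to a quotient, one needs a kernel that every symmetry preserves. The construction of such a kernel is the main task of this paper. Our method does not reach strict Calabi--Yau factors of dimension $\geq 4$.

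The kernels can also be twisted.

\begin{thm}\label{twisted}
Let $X\dashrightarrow X'$ be a birational map of hyper-K\"ahler varieties over $k$. Let $\alpha\in\Br(X)$ map into the maximal divisible subgroup of $\Br(X_{\bar k})$, and let $\alpha'\in \Br(X')$ correspond to $\alpha$. Then $D^b(X,\alpha)\simeq D^b(X',\alpha')$.
\end{thm}

For $K3^{[n]}$-type the group $\Br(X_{\bar k})$ is divisible, so this contains both theorems of \cite{MSYZ} and extends them to $k$. The next result says in what sense the equivalences are canonical. Flops and windows are defined in Section \ref{sec1}.

\begin{thm}\label{canonical}
Let $X$ be a hyper-K\"ahler variety over $k$, and let $B\in\Pic(X)_\BR$ lie on no rational affine hyperplane.
\begin{enumerate}
\item[(a)] Every flop $X_1\to Y\leftarrow X_2$ between hyper-K\"ahler models of $X$, with $Y$ projective, has a canonical equivalence $\Phi_B\colon D^b(X_1)\to D^b(X_2)$. Its kernel is a Cohen--Macaulay sheaf on $X_1\times_YX_2$. If $S_1,S_2$ are vector bundles in the $B$-window which agree over the smooth locus of $Y$, then $\Phi_B(S_1)\simeq S_2$.
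\item[(b)] Up to isomorphism, the composition of the functors $\Phi_B$ along a chain of such flops depends only on the resulting birational map $g$. If $g$ is an isomorphism, the composition is $g_*$.
\end{enumerate}
\end{thm}

Part (b) gives a monodromy action on $D^b(X)$ associated with the complexified movable cone (Corollary \ref{monodromy}). Actions of this kind are known for Slodowy slices \cite{ABM}, threefold flops \cite{DW}, and quasi-symmetric GIT quotients \cite{HLS}.

Our windows are modelled on those of Halpern-Leistner--Sam \cite{HLS}, but they need no GIT presentation. The construction of tilting bundles by quantizing in characteristic $p$ and lifting is due to Bezrukavnikov--Kaledin \cite{BK1,BK2} and Kaledin \cite{Kal2}. What we add is a slope estimate for these bundles, which shows that the resulting kernel is independent of all choices, including the prime.

\section{Windows and kernels}\label{sec1}

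\subsection{Contractions}
By a \emph{contraction} we mean a projective birational morphism $f\colon X\to Y$ from a smooth variety of dimension $n$ to a normal variety, such that no divisor is contracted and $X$ has a symplectic form \'etale locally over $Y$. We write $U\subset Y$ for the smooth locus, $F_y$ for the fibre over $y\in Y$, and $m(y)=\dim\CO_{Y,y}$. Contractions have the following properties.
\begin{enumerate}
\item[(C1)] $Y$ is Gorenstein, $Rf_*\CO_X=\CO_Y$, and $f^!\CO_Y=\CO_X$.
\item[(C2)] $f$ is an isomorphism over $U$, and $m(y)\geq 4$ for $y\notin U$ \cite{Nam1}.
\item[(C3)] $f$ is semismall, that is, $2\dim F_y\leq m(y)$ for all $y$ \cite[Lemma 2.11]{Kal1}.
\end{enumerate}
They persist over the completed local rings of $Y$, where we use the same terminology. We write $P^\vee=R\sHom(P,\CO_Y)$. We call $P\in D^b(Y)$ \emph{thin} if
\[
\CH^j(P)_y=0\quad\text{for all }y\notin U\text{ and }2j>m(y)-2 .
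\]
Part (b) of the next lemma is a case of the uniqueness of coherent intermediate extensions \cite{AB}.

\begin{lem}\label{hartogs}
Let $Y$ be affine.
\begin{enumerate}
\item[(a)] Let $P\in D^-(Y)$ satisfy $\CH^j(P)_y=0$ for $y\notin U$ and $j>m(y)-2$. Then $\Hom(P,\CO_Y)=\Hom(P|_U,\CO_U)$.
\item[(b)] If $P,P^\vee,Q,Q^\vee$ are thin and $P|_U\simeq Q|_U$, then $P\simeq Q$.
\end{enumerate}
\end{lem}

\begin{proof}
As $Y$ is Gorenstein, $R\Gamma_{Y\setminus U}(\CO_Y)$ is represented by a complex whose term in degree $m$ is the sum of the injective hulls $I_y$ of $k(y)$, for $y\notin U$ with $m(y)=m$. We have
\[
\Hom(P,I_y[i-m])=\Hom(\CH^{m-i}(P),I_y)=0\quad\text{for } i\leq 1,
\]
which proves (a). Since $\Hom(P,Q)=\Hom(P\otimes^LQ^\vee,\CO_Y)$, part (a) shows that restriction to $U$ is fully faithful on the objects $P,Q$. This gives (b).
\end{proof}

\subsection{Windows}
We write line bundles additively. Fix an $f$-very ample line bundle $L$ and a class $B\in\Pic(X)_\BR$. Let $G$ be a coherent sheaf of dimension $d>0$ on a geometric fibre of $f$. Extending the polynomial $D\mapsto\chi(G\otimes D)$ to real classes, we set
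\[
\chi\big(G\otimes(tL-B)\big)=a_dt^d+a_{d-1}t^{d-1}+\cdots,\qquad e(G)=d!\,a_d,\qquad \mu_B(G)=\frac{a_{d-1}}{a_d}.
\]
The class $Z_G=d\,L^{d-1}\cap[G]$ is that of an effective $1$-cycle of degree $d\,e(G)$, and
\begin{equation}\label{slope}
e(G)\mu_B(G)=e(G)\mu_0(G)-B\cdot Z_G,\qquad e(G)\mu_0(G)\in\BZ .
\end{equation}
In particular $\mu_{B+sL}=\mu_B-ds$. Moreover, on a finite dimensional subspace of $\Pic(X)_\BR$, the function $B\mapsto\mu_B(G)$ is Lipschitz with a constant independent of $G$.

The coefficients $a_d,a_{d-1}$ are additive, and a sheaf of dimension $<d$ has $a_d=0\leq a_{d-1}$. Hence a lower bound for the slopes of $d$-dimensional quotients passes to direct sums and to summands.

\begin{defn}
A point $y\in Y$, not necessarily closed, is \emph{critical} if $d=\dim F_y>0$ and $m(y)\leq 2d+1$. A vector bundle $S$ on $X$ lies in the \emph{$B$-window} if, on each geometric fibre $F$ over a critical point,
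\[
\mu_B(G)>0\quad\text{and}\quad\mu_{-B}(G')>0
\]
for all quotients $G$ of $S|_F$ and $G'$ of $S^\vee|_F$ of dimension $d=\dim F$.
\end{defn}

Replacing $L$ by a multiple does not change the window. For example, suppose that $f$ contracts a single Lagrangian $\BP^d$, on which $B$ has degree $b$. Then a line bundle of degree $j$ lies in the window if and only if $|j-b|<(d+1)/2$.

\begin{lem}\label{local}
Let $W_d$ be the set of all $y$ with $\dim F_y=d$ at which one of the inequalities above fails. Then $W_d$ is constructible and its formation commutes with base change. The window condition is preserved by flat base change and descends along faithfully flat base change. If it holds over $\Spec\CO_{Y,y}$, then it holds over a neighborhood of $y$.
\end{lem}

\begin{proof}
A quotient violating an inequality may be taken pure, and its slope $\mu_0$ is bounded above by \eqref{slope}. By Grothendieck's lemma \cite[Lemma 1.7.9]{HuL}, such quotients have finitely many Hilbert polynomials. The function $\mu_{\pm B}$ is locally constant on the corresponding relative Quot schemes, which are proper. Thus $W_d$ is closed in $\{y:\dim F_y=d\}$ and commutes with base change. The window condition says that $m(y)\geq 2d+2$ on $W_d$ for all $d>0$, and the other claims follow.
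\end{proof}

Let $S,T$ be any vector bundles on $X$, and suppose that $Rf_*\sHom(S,T)$ is not thin. By (C3) and base change for top cohomology, there is a geometric fibre $F$ of dimension $d$ over a critical point with
\begin{equation}\label{top}
0\neq H^d\big(F,\sHom(S,T)|_F\big)^*=\Hom(T|_F,S\otimes\omega_F).
\end{equation}
Here $\omega_F$ is the dualizing sheaf, which is pure of dimension $d$. For $u\neq 0$ in this space, let $G_u$ be the image of $u$, and let $G'_u$ be the image of the transpose $S^\vee|_F\to T^\vee\otimes\omega_F$. We claim that
\begin{equation}\label{dual}
e(G_u)=e(G'_u),\qquad \mu_B(G_u)+\mu_{-B}(G'_u)\leq 0 .
\end{equation}
Indeed, $G_u$ is pure, so the higher cohomology sheaves of its Grothendieck dual have dimension $\leq d-2$ \cite[Proposition 1.1.10]{HuL}. By Serre duality, $\sHom(G_u,\omega_F)$ therefore has multiplicity $e(G_u)$ and $\mu_{-B}$ equal to $-\mu_B(G_u)$. It contains $G'_u$, so $e(G'_u)\leq e(G_u)$. Equality holds by symmetry, and \eqref{dual} follows. As an immediate consequence we obtain:

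\begin{lem}\label{thin}
If $S$ and $T$ lie in the $B$-window, then $Rf_*\sHom(S,T)$ is thin. \qed
\end{lem}

\subsection{Tilting systems}
Let $X_a\to Y$ be finitely many contractions with the same base. Their Picard groups are all equal to $\Pic(U)$. A \emph{system} $S=(S_a)$ consists of vector bundles $S_a$ on $X_a$ extending one vector bundle on $U$. By Hartogs' theorem, they have the same endomorphism algebra $\End(S)$.

For $Y$ affine, a system $T$ is \emph{tilting} if each $T_a$ generates $D^b(X_a)$ and has no higher self-extensions. With $\Lambda=\End(T)$, we then have an equivalence
\[
\Phi_T=\RHom(T_1,-)\otimes^L_\Lambda T_2\colon D^b(X_1)\xrightarrow{\simeq}D^b(X_2),
\]
which is the identity over $U$. Its kernel is $K_T=T_1^\vee\boxtimes^L_\Lambda T_2$.

\begin{prop}\label{unique}
Let $T$ be a tilting system on $X_1,X_2$.
\begin{enumerate}
\item[(a)] $K_T$ is a Cohen--Macaulay sheaf on $X_1\times_YX_2$. An automorphism of $K_T$ which is the identity over $U$ is the identity.
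\item[(b)] Let $S$ be another system. If $T_a$ and $S_a$ lie in the $B$-window for $a=1,2$, then the identification over $U$ extends to an isomorphism $\Phi_T(S_1)\simeq S_2$. If $S$ is also tilting, the identification of kernels over $U$ extends to $K_S\simeq K_T$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) We argue as in \cite{BKR}, and may take $k=\bar k$. For closed points $x_a\in X_a$, consider the $\Lambda$-modules $V_a=\Hom(T_a,\CO_{x_a})$. Then
\[
\Ext^i(K_T,\CO_{(x_1,x_2)})=\Ext^i(\Phi_T\CO_{x_1},\CO_{x_2})=\Ext^i_\Lambda(V_1,V_2).
\]
This vanishes for $i<0$, and for $i>n$ by Serre duality. It vanishes for all $i$ if $x_1,x_2$ have different images in $Y$. Thus $K_T$ has Tor-amplitude in $[-n,0]$, and its support has codimension $\geq n$ by (C3). By the acyclicity lemma it is a Cohen--Macaulay sheaf. It equals the underived tensor product, on which the two actions of $\CO_Y$ agree. Finally, $\End(K_T)$ is the center of $\Lambda$, which is torsion-free.

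(b) We have
\begin{align*}
\RHom(S_2,\Phi_TS_1)&=\RHom(T_1,S_1)\otimes^L_\Lambda\RHom(S_2,T_2),\\
\RHom(\Phi_TS_1,S_2)&=\RHom(T_2,S_2)\otimes^L_\Lambda\RHom(S_1,T_1).
\end{align*}
The four factors are thin by Lemma \ref{thin}, so both complexes satisfy the hypothesis of Lemma \ref{hartogs}(a). By (C1) they are dual to each other. Hence the identification over $U$ and its inverse both extend to morphisms on $X_2$. These are mutually inverse, since $\End(S_2)$ and $\End(\Phi_TS_1)=\End(S_1)$ are torsion-free.

If $S$ is tilting, then $S_1^\vee\boxtimes S_2$ is a tilting bundle on $X_1\times X_2$. Under the resulting equivalence, $K_T$ corresponds to the bimodule $\RHom(S_2,\Phi_TS_1)=\End(S)$. So does $K_S$.
\end{proof}

\subsection{Flop kernels}
A \emph{flopping collection} over $Y$ is a finite collection of contractions $X_a\to Y$ with relatively very ample line bundles $L_a$, such that each $-L_a$ is relatively ample on some $X_b$. A variety may occur more than once. Slopes on $X_a$ are always taken with respect to $L_a$. A \emph{flop} is a flopping collection with two members and $L_2=-L_1$.

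We say that $B$ is \emph{$N$-generic} if $B\cdot Z\notin\BZ$ for each nonzero effective $1$-cycle $Z$ in a geometric fibre of some $X_a\to Y$ with $L_a\cdot Z\leq N$. It is \emph{generic} if it is $N$-generic for every $N$, that is, if $B\cdot Z$ is always irrational.

\begin{thm}\label{exist}
For every flopping collection there is an integer $N$ with the following property. Let $B$ be $N$-generic, and for each $a$ let $X_a\to Y_a\to Y$ be a factorization through a contraction. Then there are $\epsilon>0$ and, \'etale locally on $Y$, a tilting system $T$ such that each $T_a$ lies in the $(B+sL_a)$-window for $|s|\leq\epsilon$, both over $Y$ and over $Y_a$.
\end{thm}

We prove this in Section \ref{sec2}. It has the following consequence, in which the varieties need not be proper or globally symplectic.

\begin{cor}\label{kernel}
Let $X_1\to Y\leftarrow X_2$ be a flop, and let $B$ be $N$-generic for $N$ as above. There is a unique sheaf $K_B$ on $X_1\times_YX_2$, trivialized over $U$, which \'etale locally on $Y$ equals $K_T$ for every tilting system $T$ in the $B$-window. It has the following properties.
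\begin{enumerate}
\item[(a)] It is Cohen--Macaulay and defines an equivalence $\Phi_B$, with $\Phi_B(S_1)\simeq S_2$ for each system $S$ in the $B$-window.
\item[(b)] It is compatible with \'etale base change, field extensions, and isomorphisms of flops respecting $B$, including semilinear ones.
\item[(c)] It depends on $B$ only through its degrees on contracted curves. We have $K_{B+M}=K_B\otimes(M^{-1}\boxtimes M)$ for line bundles $M$, and $K_{B+sL_1}=K_B$ for small $s$.
\item[(d)] If $B$ is generic, it is independent of the choice of $L_1$.
\end{enumerate}
\end{cor}

\begin{proof}
Theorem \ref{exist} gives sheaves $K_T$ over an \'etale cover of $Y$. By Proposition \ref{unique}, they are identified on overlaps by unique isomorphisms respecting the trivializations. They therefore descend. The unit and counit for $\Phi_B$ and its right adjoint commute with \'etale base change on $Y$, so they are isomorphisms. The rest of (a) follows from Proposition \ref{unique}(b). Parts (b) and (c) follow from uniqueness and Theorem \ref{exist}. For (d), apply Theorem \ref{exist} to the union of the two flopping collections.
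\end{proof}

\subsection{Proof strategy}
For a large prime $p$, we quantize line bundles $M$ modulo $p$ and lift them to systems $T_M$ in characteristic zero. The bundle $\sHom(T_M,T_{M'})$ degenerates to the Frobenius pushforward of $M'-M$. This has two consequences. First, $T_M$ satisfies the window inequalities for the class $c_1(T_M)/\mathrm{rk}(T_M)$ up to an error $O(1/p)$. Second, if $M'-M$ is bounded and $\RHom(T_M,T_{M'})$ is not thin, we find a sheaf $G_u$ of bounded multiplicity whose slope for this class is $O(1/p)$.

By \eqref{slope}, there is no such sheaf when the class is close to $B$. Lemma \ref{hartogs} then transports Kodaira vanishing from one side of a flop to the other. This produces tilting systems whose summands do not change as the class moves near $B$, and moving it removes the error term. In Section \ref{sec3} we deduce the theorems of the introduction by descent.

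\section{Proof of Theorem \ref{exist}}\label{sec2}

We may assume $k=\BC$. Indeed, the given data are defined over a finitely generated field $k_0\subset\BC$. A solution over $\BC$ spreads out over a $\bar k_0$-variety, and by the constructibility in Lemma \ref{local} it specializes to a solution over $\bar k_0$. This is defined over a finite extension of $k_0$, hence over an \'etale cover of the model of $Y$ over $k_0$. We then extend scalars to $k$. We may also assume $Y=\Spec R$.

\subsection{Preparations}\label{prep}
For each $a$, Serre vanishing gives exact sequences of vector bundles on $X_a$
\begin{equation}\label{res}
0\to E_j\to(L_a^{-k_j})^{\oplus r_j}\to E_{j-1}\to 0,\qquad H^1(E_{j-1}\otimes L_a^{k_j})=0,
\end{equation}
for $1\leq j\leq n+1$, with $E_0=\CO$ and $k_j>0$. Let $\ell$ bound all the $k_j$, and put
\[
\Delta=\{iL_a: |i|\leq\ell,\ a\text{ arbitrary}\}.
\]
Let $e_0$ bound $e(\CO_F)$ for all geometric fibres $F$ of the $X_a\to Y$. For $D\in\Delta$ and $0<d\leq n/2$, the module $H^d(X_b,D)$ has support of dimension $\leq n-2d$ by (C3). By Noether normalization, there is an integer $c\geq 1$ such that each of these modules is generated by $c$ elements over some subalgebra of $R$ with $n-2d$ generators. We set
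\[
N=ne_0c .
\]
Now fix an $N$-generic class $B$ and a closed point $y\in Y$.

\begin{lem}\label{picbr}
Let $X\to Y$ be a contraction over $\BC$, and let $F=F_y$.
\begin{enumerate}
\item[(a)] Over the henselization or the completion of $\CO_{Y,y}$, the Picard group of $X$ is $H^2(F,\BZ)$ and its Brauer group is $H^3(F,\BZ)_{\mathrm{tors}}$.
\item[(b)] Over an \'etale neighborhood of $y$, there is an exact symplectic form on $X$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Since $R^1f_*\CO=R^2f_*\CO=0$, the exponential sequence gives the Picard group over the analytic germ at $y$. Grothendieck existence and Artin approximation \cite{Art} transfer this to the other two settings. The Brauer group is then given by the Kummer sequence and proper base change.

(b) A symplectic form $\omega$ equals $d\wh\eta$ on the formal neighborhood of $F$ \cite[Corollary 2.8]{Kal1}. By the theorem on formal functions, there is an algebraic form $\eta$ congruent to $\wh\eta$ modulo $\mathfrak m_y^2$. Then $d\eta\equiv\omega$ modulo $\mathfrak m_y$, so $d\eta$ is nondegenerate along $F$.
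\end{proof}

After passing to an affine \'etale neighborhood of $y$, we have a form $\eta$ on $U$ such that $d\eta$ is symplectic. By Hartogs' theorem it extends, with the same property, to every $X_a$. We also have a lattice $\Gamma$ mapping to $\Pic(U)$, which contains the $L_a$, has $B\in\Gamma_\BR$, and surjects onto the Picard group over $\wh R=\wh\CO_{Y,y}$. We fix a norm on $\Gamma_\BR$. A hat will denote base change to $\wh R$.

We spread out all these data over a subring $O\subset\BC$ which is smooth over $\BZ$, so that $y$ becomes a section. After localizing $O$, the following remain valid on all geometric fibres over $O$:
\begin{itemize}
\item smallness and (C1)--(C3), for $X_a\to Y$ and for $X_a\to Y_a$;
\item the nondegeneracy of $d\eta$, the sequences \eqref{res}, and the bounds $e_0$ and $c$ (the latter on the original affine variety);
\item the Kawamata--Viehweg vanishing $H^{>0}(X_b,D)=0$ for those $D\in\Delta$ which are relatively nef on $X_b$.
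\end{itemize}
For every large prime $p$, we choose an embedding of $O$ in the Witt vectors $W=W(\bar{\mathbb F}_p)$. From now on, $C$ denotes constants independent of $p$, of $M\in\Gamma$, and of the fibres considered.

\subsection{Quantized line bundles}
Let $R_W$ be the model of $R$ over $W$. We use the rings
\[
R_0=R_W/p,\qquad R_1=R_0[[h]],\qquad R_2=R_1[h^{-1}],\qquad R_3=\varprojlim_j R_W[[h]][h^{-1}]/p^j .
\]
A superscript $i$ denotes base change to $R_i$. For $(i,t)=(1,h)$ or $(3,p)$, the ring $R_i$ is $t$-adically complete and $R_i/t=R_{i-1}$.

We use two facts about vector bundles $\CV$ on $X_a^i$ in these two cases. First, $H^j(\CV/t)=0$ implies $H^j(\CV)=0$ by Nakayama's lemma. For $j=1$, sections of $\CV/t$ then lift. Second, Hartogs' theorem gives $H^0(X_a^i,\CV)=\varprojlim H^0(U^i,\CV/t^j)$. Hence, if bundles on $X_a^i$ and $X_b^i$ are identified formally along $U^{i-1}$, then their global sections are identified, and so are their restrictions to $U^i$.

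The input from quantization is the following theorem of Bezrukavnikov--Kaledin, in the form given in \cite[Sections 1.1--1.4]{BV}. We identify a variety with its Frobenius twist as a scheme, and write $\Fr$ for the absolute Frobenius.

\begin{thm}[\cite{BK2}]\label{BK}
Let $V$ be a smooth variety over $\bar{\mathbb F}_p$, $p>2$, with a symplectic form $d\eta$. A Frobenius-constant quantization of $V$ is a locally free $\CO_V[[h]]$-algebra which reduces to $\Fr_*\CO_V$ modulo $h$ and is Azumaya after inverting $h$. The isomorphism classes of such quantizations compatible with $\eta$ admit a map $\rho$ to $H^1_{\textup{\'et}}(V,\CO^*/\CO^{*p})$, which commutes with restriction to open subsets. This map is injective if $H^1(V,\CO/\CO^p)=0$ and surjective if $H^2(V,\CO/\CO^p)=0$.
\end{thm}

We do not use the formula for the Brauer class in \cite{BK2}, which was corrected in \cite{BV}. Our Azumaya algebra will be split only in characteristic zero.

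By (C1) and (C2) we have
\begin{equation}\label{van}
H^{>0}(X_a^0,\CO)=0,\qquad H^1(U^0,\CO)=H^2(U^0,\CO)=0 .
\end{equation}
Hence each $X_a^0$ has a quantization $\CA$ with $\rho=0$, and these agree on $U^0$. Again by \eqref{van}, each $M\in\Gamma$ deforms, uniquely up to isomorphism, to a locally free right $\CA$-module $\CM$ of rank one, and these modules agree on $U^0$. By Grothendieck existence, $\CA$ and $\CM$ are sheaves on the $X_a^1$, identified over $U^1$. The bundle $\sHom_\CA(\CM,\CM')$ reduces modulo $h$ to $\Fr_*(M'-M)$.

Next we lift from $R_2$ to $R_3$. The bundle $\CE=\sEnd_\CA(\CM)$ has no higher cohomology on $X_a^1$. Its module of sections reduces to $\Fr_*R_0$, so it is maximal Cohen--Macaulay. Therefore \eqref{van} holds on $X_a^2$ and $U^2$ for each of $\CO$, $\CA$, and $\CE$. In particular,
\[
H^2(X_a^2,\CA/\CO)=0,\qquad H^1(U^2,\CA/\CO)=0 .
\]
The first group contains the obstructions to lifting the Azumaya algebra $\CA$, and the second contains the obstructions to lifting the identifications over $U^2$. For the modules $\CM$, the same roles are played by $H^2(X^2_a,\CE)$ and $H^1(U^2,\CE)$. Thus $\CA$ and all $\CM$ lift to the $X_a^3$, compatibly over $U^3$.

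Let $K$ be the fraction field of the $p$-adic completion of $W[[h]][h^{-1}]$. The completion of $R_3[p^{-1}]$ along the section $y$ is $\wh\CO_{Y_K,y}$. An $O$-linear isomorphism $\bar K\simeq\BC$ therefore gives a flat map $R_3\to\wh R$. The algebra $\CA$ has degree $p^{n/2}$, so for large $p$ it splits on $\wh X_a$ by Lemma \ref{picbr}(a). Two splittings over $\wh U$ differ by a line bundle, which extends to each $\wh X_a$. We may thus write $\CA=\sEnd(T_0)$ for a system $T_0$ on the $\wh X_a$. We obtain systems
\[
T_M=\CM\otimes_\CA T_0,\qquad \mathrm{rk}(T_M)=p^{n/2},\qquad \sHom(T_M,T_{M'})=\sHom_\CA(\CM,\CM').
\]
Since the canonical bundle is trivial, $c_1(\Fr_*M)=p^{n-1}M$ up to torsion. Line bundles lift uniquely, so $c_1(T_M)/p^{n/2}$ is represented by
\[
\gamma_M=\gamma_0+M/p\in\Gamma_\BQ
\]
for some $\gamma_0\in\Gamma_\BQ$. We put $T_M^{(a)}=\bigoplus_{i=1}^\ell T_{M-iL_a}$.

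\begin{lem}\label{gen}
Let $M\in\Gamma$.
\begin{enumerate}
\item[(a)] If $D\in\Delta$ is relatively nef on $X_b$, then $\Ext^{>0}(T_M,T_{M+D})=0$ on $\wh X_b$.
\item[(b)] The bundle $T_M^{(a)}$ generates $D^b(\wh X_a)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from $H^{>0}(X_b^0,D)=0$ by Nakayama's lemma and flat base change.

For (b), tensor \eqref{res} with $M$. By induction on $j$, the vanishing in \eqref{res} lets us lift each surjection, together with its kernel, to $\CA$-modules over $R_1$ and then over $R_3$. This gives an exact sequence of vector bundles on $\wh X_a$
\[
0\to E\to P_{n+1}\to\cdots\to P_1\to T_M\to 0,\qquad P_j=T_{M-k_jL_a}^{\oplus r_j}.
\]
Since $\Ext^{n+1}(T_M,E)=0$, the bundle $T_M$ lies in the thick subcategory generated by $T_M^{(a)}$. By induction, so does $T_{M+jL_a}$ for all $j\geq0$. By uniqueness of deformations, $T_{M+jpL_a}\simeq T_M\otimes L_a^j$. These bundles generate, as $L_a$ is ample.
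\end{proof}

\subsection{Slope estimates}

\begin{prop}\label{estimate}
Let $F$ be a geometric fibre of dimension $d$, defined over $\Omega$, over a critical point of $\wh X_a\to\wh Y$. Let $u\colon T_M|_F\to G$ be a quotient of dimension $d$, and let $v$ be the dimension of the $\Omega$-span of $u\circ\End(T_M)$. Then:
\begin{enumerate}
\item[(a)] $\mu_{\gamma_M}(G)\geq -C/p$;
\item[(b)] $e(G)\leq e_0\,v\,p^{d-n/2}$;
\item[(c)] $h^d\big(F,\sHom(T_M,T_{M+D})|_F\big)\leq c\,p^{n-2d}$ for $D\in\Delta$.
\end{enumerate}
Parts \textup{(a)} and \textup{(b)} also hold for $T_M^\vee$ and $-\gamma_M$. Part \textup{(a)} and its dual version also hold for $\wh X_a\to\wh Y_a$.
\end{prop}

\begin{proof}
We first specialize the point. Its image $y_3\in Y^3$ has codimension $\leq 2d+1$, by flatness. All closed points of $Y^3$ lie in $\{p=0\}$. Let $y_2\in Y^2$ be a generic point of $\overline{\{y_3\}}\cap\{p=0\}$. Likewise, taking the closure in $Y^1$, let $y_0\in Y^0$ be a generic point of $\overline{\{y_2\}}\cap\{h=0\}$. These schemes are Cohen--Macaulay, so the codimension of $y_i$ in $Y^i$ is the same for $i=3,2,0$. By (C3) for $X^0_a\to Y^0$ and semicontinuity, \emph{all three fibres have dimension $d$}.

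Choose a valuation ring of $\Omega$ centered at $y_2$, and a valuation ring of its residue field centered at $y_0$. This gives a geometric point $\Spec\Omega_0\to Y^0$. Its pullback under $\Fr\colon Y^0\to Y^0$ is the spectrum of a finite local $\Omega_0$-algebra $A$. The restriction of $\Fr_*\CO$ to the fibre over $\Omega_0$ is the structure sheaf of
\[
\wt F=X_a^0\times_{Y^0}\Spec A .
\]
The closed fibre $F'$ of $\wt F\to\Spec A$ is a geometric fibre over $y_0$.

Let $\CE=\sEnd_\CA(\CM)$. Composition with $u$ presents $T_M^\vee\otimes G$ as the quotient of $\CE|_F$ by a right ideal. Take flat limits of this quotient along the two valuation rings. The result is a quotient of $\CO_{\wt F}$ by an ideal, say $\CO_Z$. As $\Fr^*L_a=pL_a$, we have
\[
\chi(\CO_Z\otimes L_a^{pt})=\chi(T_M^\vee\otimes G\otimes L_a^t).
\]
Comparing the two leading coefficients gives
\begin{equation}\label{compare}
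p^d\,e(\CO_Z)=p^{n/2}\,e(G),\qquad \mu_0(\CO_Z)=p\,\mu_{\gamma_M}(G).
\end{equation}

Let $\bar A$ be the image of $A$ in $H^0(\CO_Z)$. A composition series of $\bar A$ induces a filtration of $\CO_Z$ with $\dim\bar A$ graded pieces, each a quotient of $\CO_{F'}$. A piece of dimension $d$ has multiplicity $e\leq e_0$, because $\dim F'=d$. By \cite{Got}, its Hilbert polynomial has the form
\[
\sum_{i=1}^{r}\binom{t+b_i-i+1}{b_i},\qquad d=b_1=\dots=b_e>b_{e+1}\geq\dots\geq b_r\geq0,
\]
so its slope $\mu_0$ is at least $-de_0/2$. Therefore
\[
\mu_0(\CO_Z)\geq -de_0/2,\qquad e(\CO_Z)\leq e_0\dim\bar A .
\]
With \eqref{compare}, this proves (a).

For (b) it remains to show that $\dim\bar A\leq v$. At each of the two specializations, consider the module spanned over the valuation ring by the image of $H^0(\CE)$ in the sections of the flat family. It is finitely generated and torsion-free, hence free. Since sections of $\CE$ lift, its reduction surjects onto the corresponding span on the special fibre. So the dimension of the span cannot increase. It starts as $v$ and ends as $\dim\bar A$.

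For (c), top cohomology commutes with base change at all three points. By semicontinuity, the left side is at most
\[
\dim_{\Omega_0}H^d(\wt F,D)=\dim_{\Omega_0}\big(H^d(X_a^0,D)\otimes_{R_0}A\big).
\]
This number is unchanged by the \'etale base change made in Section \ref{prep}. Before that base change, the module has $c$ generators over a subalgebra generated by elements $z_1,\dots,z_{n-2d}$. Each $z_i^p$ is a scalar in $A$, which gives (c).

For $T_M^\vee$ we use the opposite algebra of $\CE$. For $Y_a$, which is proper over $Y$, the proof of (a) is the same, with $e_0$ replaced by a bound for the fibres over $Y_a$.
\end{proof}

\begin{prop}\label{gap}
There is $\delta>0$ such that the following holds for all large $p$. If $\|\gamma_M-B\|<\delta$ and $D\in\Delta$, then $\RHom_{\wh X_b}(T_M,T_{M+D})$ is thin for every $b$.
\end{prop}

\begin{proof}
Suppose not. By \eqref{top}, there is a critical fibre $F$ of dimension $d$ with
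\[
Q=\Hom(T_{M+D}|_F,T_M\otimes\omega_F)\neq0 .
\]
The finite dimensional algebras $\End(T_{M+D})\otimes_{\wh R}\Omega$ and $\End(T_M)\otimes_{\wh R}\Omega$ have commuting actions on $Q$. As $\Omega$ is algebraically closed, a simple sub-bimodule of $Q$ has the form $V\otimes_\Omega V'$ with $V,V'$ simple. Let $u$ be a nonzero pure tensor in it. The modules generated by $u$ over the two algebras have dimensions $\dim V$ and $\dim V'$. By Proposition \ref{estimate}(c), one of these is at most $\sqrt c\,p^{n/2-d}$. Applying Proposition \ref{estimate}(b) to $G_u$ or to $G'_u$, we get
\[
e(G_u)=e(G'_u)\leq e_0\sqrt c .
\]
Thus $Z_{G_u}$ has degree at most $N$. Effective $1$-cycles of degree $\leq N$ in fibres define only finitely many linear forms on $\Gamma$. Since $B$ is $N$-generic, \eqref{slope} shows that $|\mu_B(G_u)|\geq\delta_0$ for some $\delta_0>0$ independent of $p$.

On the other hand, Proposition \ref{estimate}(a) bounds both $\mu_B(G_u)$ and $\mu_{-B}(G'_u)$ below by $-C(\delta+1/p)$. By \eqref{dual} we get $|\mu_B(G_u)|\leq C(\delta+1/p)$. This is a contradiction when $\delta$ is small and $p$ is large.
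\end{proof}

\subsection{End of proof}
Let $p$ be large, and suppose that $\|\gamma_M-B\|<\delta/2$.

We first claim that $T_M\oplus T_M^{(a)}$ has no higher self-extensions on any $\wh X_b$. Take two of its summands $T_{M'}$ and $T_{M'+iL_a}$, so that $|i|\leq\ell$. By Proposition \ref{gap}, the complex $\RHom_{\wh X_b}(T_{M'},T_{M'+iL_a})$ and its dual are thin. By Lemma \ref{hartogs}(b), it is independent of $b$. In a flopping collection we can choose $b$ such that $iL_a$ is relatively nef on $X_b$. The claim then follows from Lemma \ref{gen}(a).

By Lemma \ref{gen}(b), the bundle $T_M^{(a)}$ is therefore tilting on $\wh X_a$. It is then tilting on every $\wh X_b$, by the following standard argument \cite{BKR,BK1}. Its endomorphism algebra has finite global dimension, so it generates an admissible subcategory of $D^b(\wh X_b)$. By Grothendieck duality and (C1), the left and right orthogonals of this subcategory agree. They vanish because $\wh X_b$ is connected.

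The same argument applies to $T^{(a)}_{M+L_a}$. Both tilting bundles are summands of $T_M\oplus T_M^{(a)}$, so each is projective with respect to the other. Hence
\begin{equation}\label{constant}
T_M^{(a)}\text{ and }T^{(a)}_{M+L_a}\text{ have the same indecomposable summands.}
\end{equation}

Now choose $M$ with $\|\gamma_M-B\|\leq C/p$, and let $T=T_M^{(1)}$. Choose $\epsilon>0$, independent of $p$, with $2\epsilon\|L_a\|<\delta/4$ for all $a$. Put $j=\lfloor2\epsilon p\rfloor$. Let $T_{M'}$ be one of the $\ell$ summands of $T$. It is a summand of $T^{(a)}_{M'+L_a}$. By repeated use of \eqref{constant}, it is also a summand of a sum of copies of $T^{(a)}_{M'+jL_a}$. Thus Proposition \ref{estimate}(a) shows that its $d$-dimensional quotients $G$ on $d$-dimensional critical fibres of $\wh X_a$ satisfy $\mu_{B+2\epsilon L_a}(G)\geq-C/p$. Consequently
\[
\mu_{B+sL_a}(G)\geq d\epsilon-C/p>0\qquad\text{for }|s|\leq\epsilon .
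\]
Using $-j$ instead of $j$ gives the inequality for $T_{M'}^\vee$. This applies over both $\wh Y$ and $\wh Y_a$. We now fix $p$, and have proved the theorem over $\wh R$.

It remains to algebraize $T$. The finitely many simple $\End(T)$-modules correspond to objects $\Sigma_i\in D^b(\wh X_a)$ supported on the closed fibre. These are pushed forward from the subscheme defined by $\mathfrak m_y^r$, for some $r$. By Artin approximation \cite{Art}, there is a system $T'$ over an \'etale neighborhood of $y$ which agrees with $T$ modulo $\mathfrak m_y^r$. Then
\[
\RHom(\wh T'_a,\Sigma_i)\simeq\RHom(T_a,\Sigma_i)\quad\text{for all } i.
\]
These groups determine the terms of a minimal projective resolution of $\RHom(T_a,\wh T'_a)$, so $\wh T'_a\simeq T_a$. By faithful flatness and Lemma \ref{local}, after shrinking the neighborhood, $T'$ is tilting and lies in the required windows for $s=\pm\epsilon$. Slopes are affine in $s$, so the same holds for $|s|\leq\epsilon$. Finitely many such neighborhoods cover $Y$. \qed

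\section{Proofs of Theorems \ref{main}, \ref{twisted}, and \ref{canonical}}\label{sec3}

\subsection{Birational models}\label{models}
Let $X$ be hyper-K\"ahler. The interior of the movable cone of $X_{\bar k}$ is divided by a locally finite arrangement of rational hyperplanes into the ample cones of its hyper-K\"ahler models; see \cite{AV,Mar} and \cite[Corollary 1.1.5]{BCHM}. Let $\Mov$ be the intersection of this open convex cone with $\Pic(X)_\BR$. It contains an ample class, so it inherits a decomposition into chambers.

A rational class $H\in\Mov$ defines a $k$-variety $Y=\Proj\bigoplus_m H^0(X,mH)$. If $H$ lies in a chamber, then $Y$ is the hyper-K\"ahler model of that chamber. In general, the model $X_1$ of any chamber whose closure contains $H$ has a contraction $X_1\to Y$.

Let $L$ be ample on such an $X_1$. No hyperplane of the arrangement contains $L$. So for small $\epsilon>0$, the classes $H-\epsilon L$ lie in a single chamber, and $-L$ is ample over $Y$ on its model. Thus any finite set of polarized models over $Y$ extends to a flopping collection. In particular, adjacent chambers are related by a flop, and any two models are related by a chain of flops.

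If $B$ lies on no rational affine hyperplane, it is generic for all these collections. Indeed, a nonzero effective $1$-cycle on a model defines a nonzero integral linear form on $\Pic(X)$.

\subsection{Proof of Theorem \ref{canonical}}
Part (a) is Corollary \ref{kernel}. For (b), we begin with chains over a fixed base.

\begin{lem}\label{loop}
Let $X_0,X_1,\dots,X_r=X_0$ be models over $Y$ as above, and let $X_j\to Y_j\leftarrow X_{j+1}$ be flops over $Y$, with $Y_j$ projective. Then the composition $\Psi$ of the functors $\Phi_B$ is isomorphic to the identity.
\end{lem}

\begin{proof}
After adding a large ample class from $Y_j$, the two polarizations of the $j$-th flop become ample. This does not change slopes over $Y_j$. We put all these polarized models in a flopping collection over $Y$, and apply Theorem \ref{exist} with the factorizations through the $Y_j$. \'Etale locally on $Y$, we get a tilting system $T$ which lies in the $B$-window of every flop in the chain.

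By Corollary \ref{kernel}(a), we have $\Psi(T_0)\simeq T_0$ by an isomorphism which is the identity over $U$. It therefore commutes with $\End(T_0)$, so the kernel of $\Psi$ corresponds to the diagonal bimodule. Thus $\Psi$ is the identity \'etale locally on $Y$. It follows that $\Psi$ fixes the structure sheaves of all geometric points, and so it is the tensor product with a line bundle \cite[Corollary 5.23]{Huy}. This line bundle is trivial over $U$, hence trivial.
\end{proof}

A chain of flops determines a sequence of chambers. A chamber determines its model, with the birational map from $X$, up to unique isomorphism. By Corollary \ref{kernel}(b), it suffices to show that a closed sequence gives the identity functor.

By Lemma \ref{loop}, each flop may be replaced by a sequence of crossings between adjacent chambers over its base. The cone $\Mov$ is convex and the arrangement is locally finite. Hence a closed sequence of such crossings can be reduced to the empty one by inserting and deleting two kinds of loops: crossing a wall and returning, and going around a face of codimension two. Each of these lies over a single $Y$, so Lemma \ref{loop} applies. \qed

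\medskip

We now let $B$ vary. Let $\sigma$ be the common facet of two adjacent chambers. By Corollary \ref{kernel}(c), the kernel $K_B$ of its flop is defined and locally constant outside a locally finite set of hyperplanes parallel to $\sigma$. Let $J_\sigma\subset\Pic(X)_\BR$ be the union of those hyperplanes across which it changes. The group $\Pic(X)\rtimes\mathrm{Bir}(X)$ acts on
\[
\mathcal K=\big(\Pic(X)_\BR+i\Mov\big)\setminus\bigcup_\sigma\big(J_\sigma+i\bar\sigma\big).
\]

\begin{cor}\label{monodromy}
The functors $\Phi_B$, together with line bundles and isomorphisms of models, define a homomorphism
\[
\pi_1\big([\mathcal K/\Pic(X)\rtimes\mathrm{Bir}(X)]\big)\to\mathrm{Aut}\,D^b(X).
\]
\end{cor}

\begin{proof}
To a path $B+i\omega$ in general position we assign the composition of the functors $\Phi_B$ at the moments when $\omega$ crosses a facet. During a general homotopy, the value of $B$ at a crossing moves in the complement of $J_\sigma$, and the sequence of crossings changes by the two kinds of loops above. At these changes we may take $B$ on no rational affine hyperplane. By Theorem \ref{canonical}(b), the composition is therefore invariant under homotopy. It is equivariant by Corollary \ref{kernel}(b, c).
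\end{proof}

\subsection{Proof of Theorem \ref{twisted}}
By Section \ref{models}, we may assume that $X\to Y\leftarrow X'$ is a flop. Choose a generic $B$, and gerbes for $\alpha,\alpha'$ which are identified over $U$. By Lemma \ref{picbr}(a), the Brauer group of $X$ over the strict henselization at a closed point of $Y$ is finite. The divisibility hypothesis thus implies that $\alpha$ is trivial over an \'etale cover $\{Y_i\to Y\}$.

Choose $\alpha$-twisted line bundles $M_i$ over $Y_i$. By smoothness, their restrictions over $U$ extend to $\alpha'$-twisted line bundles $M'_i$ on the other side of the flop. Choose also an $\alpha$-twisted vector bundle $E$ on $X$ of rank $r>0$. The classes
\[
B_i=B+c_1(E\otimes M_i^{-1})/r
\]
are generic, and $B_i-B_j=c_1(M_j\otimes M_i^{-1})$ on overlaps. By Corollary \ref{kernel}(b, c), the twisted sheaves $K_{B_i}\otimes(M_i^{-1}\boxtimes M'_i)$ are identified on overlaps by unique isomorphisms extending the given ones over $U$. They descend to a twisted sheaf on $X\times_YX'$. The resulting functor $D^b(X,\alpha)\to D^b(X',\alpha')$ is an equivalence \'etale locally on $Y$, hence an equivalence. \qed

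\subsection{Proof of Theorem \ref{main}}
The birational map $X\dashrightarrow X'$ is an isomorphism in codimension one. Let $H_0$ be ample on $X$, let $H_1$ be ample on $X'$, and put
\[
H_t=(1-t)H_0+tH_1,\qquad X_t=\Proj\bigoplus_mH^0(X,mH_t),\qquad t\in[0,1]\cap\BQ .
\]
All section rings in this proof are finitely generated by \cite{BCHM}.

Choose a connected finite \'etale Galois cover $\wt X\to X$, with group $\Pi$, which over its field of constants is a product
\[
\wt X=V_0\times V_1\times\dots\times V_s .
\]
Here $V_0$ is an abelian variety, and each other factor is hyper-K\"ahler or a simply connected Calabi--Yau threefold. Such a cover exists because a connected \'etale cover of such a product over $\bar k$ is again of this form. By uniqueness of the decomposition \cite[Section 3]{Bea}, each element of $\Pi$ is a product of semilinear isomorphisms between the factors.

Since $H^1(V_j,\CO)=0$ for $j>0$, the pullback of $H_t$ is a sum of classes $H_{t,j}$ from the factors. Its section ring is a Segre product, whose $\Proj$ is a product $\wt X_t=\prod_jV_{j,t}$. We have $X_t=\wt X_t/\Pi$.

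The variety $X_t$ is isomorphic to $X$ in codimension one and has torsion canonical class, so its singularities are canonical. By \cite{Tak}, resolving them does not change the fundamental group. Hence $\wt X_t\to X_t$ is an \'etale $\Pi$-cover for every $t$. In particular $\wt X_1$ is smooth, and each $V_{j,1}$ is a smooth model of $V_j$, isomorphic to it in codimension one.

As $t$ increases, the abelian factor does not change. Each other factor undergoes finitely many flops, between which it is smooth. For hyper-K\"ahler factors this was shown in Section \ref{models}. For threefolds it follows from \cite{BCHM} and Koll\'ar's theorem that flops preserve smoothness \cite{Kol}. At each flop, $H_{0,j}$ changes from relatively ample to relatively anti-ample. It is therefore enough to compare the smooth varieties $X_\pm=X_{t\pm\epsilon}$ on the two sides of one such value $t$. Put $Y=X_t$. The pullback of $X_-\to Y\leftarrow X_+$ under the \'etale cover $\wt X_t\to Y$ is the product of the diagrams
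\[
V_{j,-}\to V_{j,t}\leftarrow V_{j,+}.
\]

Fix an irrational number $b$. On the fibre product of the $j$-th diagram we define a sheaf $K_j$ as follows.
\begin{itemize}
\item For a hyper-K\"ahler factor which is flopped, $K_j$ is the kernel of Corollary \ref{kernel} for the generic class $B=bH_{0,j}$.
\item For every other factor, $K_j$ is the structure sheaf.
\end{itemize}
Each $K_j$ defines an equivalence. For a flopped threefold, this is the theorem of Bridgeland \cite{Bri} together with Chen's description of the kernel \cite{Chen}. So $\wt K=K_0\boxtimes\dots\boxtimes K_s$ defines an equivalence as well.

The group $\Pi$ permutes the diagrams and the classes $H_{0,j}$. By Corollary \ref{kernel}(b), it permutes the sheaves $K_j$ through canonical isomorphisms, which satisfy the cocycle condition by uniqueness. Hence $\wt K$ descends to a sheaf on $X_-\times_YX_+$. The associated $k$-linear functor is an equivalence after an \'etale cover of $Y$, so $D^b(X_-)\simeq D^b(X_+)$. Composing these equivalences gives $D^b(X)\simeq D^b(X')$. \qed

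\end{document}
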